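# Isospectral polygons with irrational angles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all polygons that are isospectral to a given flat polygon whose angles are irrational multiples of $\pi$. They are exactly the polygons related to it by Sunada's construction. Nothing is assumed about the side lengths or about the second polygon. In particular, the spectrum of such a polygon determines its angles and its Euler characteristic, which proves a conjecture of E. Uçar for this class. It also follows that every convex polygon with irrational angles is determined by its Dirichlet spectrum, and by its Neumann spectrum, among all polygons.

## 1 Introduction

Let $\Omega$ be a *polygon*, by which we mean a compact, connected, orientable flat surface with non-empty piecewise geodesic boundary. Any bounded polygonal domain in the plane, possibly with holes or slits, becomes a polygon after metric completion. The *vertices* are the boundary points whose angle $\gamma\in(0,2\pi]$ differs from $\pi$.

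Following M. Kac [K], we ask what the Dirichlet or Neumann eigenvalues $\lambda_1\le\lambda_2\le\dots$ reveal about $\Omega$. The heat trace gives three invariants ([BS], [Ch]):
$$\sum_j e^{-\lambda_jt}=\frac{|\Omega|}{4\pi t}\mp\frac{|\partial\Omega|}{8\sqrt{\pi t}}+\sum_\gamma\frac{\pi^2-\gamma^2}{24\pi\gamma}+o(1)\qquad(t\searrow0).\tag{1.1}$$
The upper sign belongs to the Dirichlet problem. In nonzero constant curvature there are infinitely many heat invariants, and Uçar showed that they determine the angles and the Euler characteristic. He conjectured that these are spectral invariants of flat polygons too [U, Section 3.3].

Two older questions are closely related. The isospectral plane polygons of [GWW] and [BCDS] come from Sunada's construction [Su], and they are not convex. Is there any other source of isospectral polygons? Is a convex polygon determined by its spectrum?

For the second question, the known results concern triangles ([Du], [GM]), parallelograms and regular polygons [LR], non-obtuse trapezoids [HLR] and semi-regular polygons [EG], each within a restricted class of competitors. Converses to Sunada's theorem were obtained by Pesce [Pe], for generic metrics on a given common cover, and by Okada and Shudo [OS], for domains built from a common tile. Doyle and Rossetti [DR] proved that isospectral hyperbolic 2-orbifolds are representation equivalent. In our situation the common cover has to be produced from the spectrum.

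**Definition 1.1.** A polygon is *totally irrational* if it has a vertex and all its angles are irrational multiples of $\pi$. Two polygons form a *Sunada pair* if they are isometric to $Y/H$ and $Y/H'$, where $Y$ is a closed oriented flat surface with cone points, and $H,H'$ are subgroups of a finite isometry group of $Y$ that meet each of its conjugacy classes in equally many elements.

Let $\Omega$ be totally irrational. We will prove the following.

- For an arbitrary polygon $\Omega'$, Dirichlet isospectrality to $\Omega$ and Neumann isospectrality to $\Omega$ are each equivalent to $\Omega,\Omega'$ being a Sunada pair (see Theorem 3.7).
- The spectrum of $\Omega$ determines its number of vertices, its multiset of angles and its Euler characteristic (see Corollary 3.6).
- If $\Omega$ is a convex plane polygon, its spectrum determines it among all polygons (see Corollary 3.9).

Angles may be repeated or rationally related, and lengths may coincide in any way. For example, the class contains the isospectral pairs of [BCDS] built from a triangle with irrational angles. We do not settle these questions when both polygons have a rational angle.

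The paper is organised as follows. In Section 2 we study a class of integrals attached to closed chains of geodesics between vertices. The main difficulty is that chains of equal length can cancel each other. Using monodromy, we show that a linear relation among the integrals survives shifts of the individual integration variables by multiples of $2\pi i$. For irrational angles these shifts equidistribute, which forces a relation among the integrands. In Section 3 we express the trace of the Green's function by these integrals. We deduce that the spectrum counts closed chains of prescribed shape, and we draw the geometric consequences.

## 2 Preliminaries

### 2.1 Background on flat surfaces

Let $X$ be the double of a polygon, with its reflection $\sigma$. A vertex of angle $\gamma$ becomes a cone point of angle $\alpha=2\gamma$. Put $\nu=2\pi/\alpha$. If $\nu\in\mathbb N$ we speak of an *orbifold point*; near such a point we work in the local cover, and geodesics pass through it. The other cone points form the set $\Sigma$. We call them, and their angles, *rational* or *irrational* according to $\nu$.

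A *segment* is a geodesic without points of $\Sigma$ in its interior. It is a *saddle connection* if both ends lie in $\Sigma$. We use three standard facts.

- Two points are joined by at most $Ce^{CR}$ segments of length at most $R$.
- Any two points of $\Sigma$ are joined by a sequence of saddle connections.
- If $\Sigma\neq\emptyset$ and there are no orbifold points, $X$ has a triangulation by saddle connections [MS].

Let $\Theta=\bigsqcup_{v\in\Sigma}\mathbb R/\alpha_v\mathbb Z$ be the set of directions at $\Sigma$. If a saddle connection of length $\ell$ starts in direction $a$, let $J_\ell a$ be the initial direction of the reversed connection. The map $J_\ell$ has finite domain.

**Definition 2.1.** Let $\tau\in\{\mathrm{id},\sigma\}$. A *closed chain* is a tuple $c=(a_1,\dots,a_n)$ of initial directions of saddle connections, of lengths $\ell_1,\dots,\ell_n$, such that $J_{\ell_j}a_j$ and $a_{j+1}$ lie at the same cone point, where $a_{n+1}:=\tau a_1$. Let $\alpha_j$ be the angle of that point and put $\theta_j=a_{j+1}-J_{\ell_j}a_j\in\mathbb R/\alpha_j\mathbb Z$. The chain is *even* if $\tau=\mathrm{id}$ and *odd* if $\tau=\sigma$.

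Only finitely many angles will occur. Fix a $\mathbb Q$-linear map $\psi:\mathbb R\to\mathbb Q$ with $\psi(1)=0$ and $\psi(\nu)\ne0$ for all irrational $\nu$ that occur. The *colour* of $\alpha$ is $\kappa=\psi(\nu)/\nu$. Rational angles have colour $0$. For two irrational angles,
$$|\kappa|=|\kappa'|\iff \alpha/\alpha'\in\mathbb Q\iff\kappa=\kappa'.\tag{2.1}$$
By the Gauß–Bonnet theorem the cone angles add up to a multiple of $2\pi$. So a surface with an irrational cone point has at least two nonzero colours.

### 2.2 Chain integrals

For $2\pi/\alpha\notin\mathbb N$ let
$$D_\alpha(z)=\sum_{m\in\mathbb Z}\frac1{(z+m\alpha)^2-\pi^2}=\frac1{2\alpha}\Big(\cot\frac{\pi(z-\pi)}\alpha-\cot\frac{\pi(z+\pi)}\alpha\Big).$$
This function is even and decays exponentially as $|\operatorname{Im}z|\to\infty$. Its poles are simple and lie at $z\equiv\pm\pi \pmod\alpha$, with residues $\pm1/2\pi$. Hence
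$$D_\alpha(\pm(\pi+0)+iy)-D_\alpha(\pm(\pi-0)+iy)=\delta(y).\tag{2.2}$$

Given $\ell_1,\dots,\ell_n>0$ with sum $L$, put $W(u)=\sum\ell_j\cosh u_j$. Put $\rho_j(u)=u_{j+1}-u_j$, where $u_{n+1}=u_1$ in the even case and $u_{n+1}=-u_1$ in the odd case. A *chain integral* of *level* $n$ and *length* $L$ is a function
$$I(k)=\int_{\mathbb R^n+i\eta}e^{-kW(u)}f(u)\,du,\qquad f(u)=\prod_{j=1}^nD_{\alpha_j}\big(\theta_j+i\rho_j(u)\big),$$
where $\eta\in\mathbb R^n$ is small and generic. We call $I$ *rational* or *irrational* if all $\alpha_j$ are, and *mixed* otherwise. It is *monochromatic* if all colours agree. We will also use the deformed integrand
$$f(u;s)=\prod_jD_{\alpha_j}\big(\theta_j+i\rho_j(u+\kappa_js)\big),\qquad s\in\mathbb C^n.$$

In level $1$ we also admit *elementary* integrals. Here $f$ is rational in $e^u$, with poles in $\frac{\pi i}2\mathbb Z$ and at most a double pole at $0$. Integration by parts shows that these include $k^p\int e^{-kL\cosh u+ju}du$ for $p\in\{0,1\}$ and $j\in\mathbb Z$. They also include $e^{-kL}$ and the decaying primitives in $k$ of all these functions.

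When $\eta$ crosses a wall $\rho_j=0$, the integral changes by a residue. By (2.2) this is a chain integral of level $n-1$, obtained by deleting a factor and adding two lengths; for a double pole it is elementary. We call it a *merged* term.

Integrating over the level sets of $W$ gives
$$I(k)=k\int_L^\infty e^{-kt}P(t)\,dt,\qquad P(t)=\int_{\Gamma_\eta(t)}f\,du .$$
Here $\Gamma_\eta(t)$ is the real ball $\{W\le t\}$, pushed off the poles in the direction $\eta$ with its boundary kept in the complex fibre $W^{-1}(t)$. The function $P$ is real analytic for $t>L$, because $0$ is the only critical point of $W$ on any real linear subspace.

By the theorem on bounded moments [Mi], a Laplace transform that is $O(e^{-kL'})$ as $k\to+\infty$ comes from a function vanishing for $t<L'$. We will use this as follows.

**(S)** *Consider finitely many Laplace transforms of distributions, each supported in a half-line $[\mu,\infty)$ and analytic on $(\mu,\infty)$, with distinct thresholds $\mu$. If their sum is $O(e^{-kL'})$, then every term with $\mu<L'$ vanishes.*

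### 2.3 Monodromy

We use the homological theory of integrals depending on a parameter, as presented in [Ph] and [AGV].

Call a hyperplane *admissible* if it is given by $u_i\pm u_j=ib$ or $u_j=ib$ with $b\in\mathbb R$. On a *flat* $S$, that is, an intersection of admissible hyperplanes, some coordinates are constant. The others fall into blocks $B$, each with one free coordinate $v_B$. After translating the $v_B$,
$$W|_S=c_0+\sum_Bc_B\cosh v_B,\qquad c_0\in\mathbb R,\quad 0\le c_B\le\ell_B:=\sum_{j\in B}\ell_j,\quad |c_0|\le L-\sum_B\ell_B.$$
Put $\operatorname{Crit}S=\{c_0+\sum\pm c_B\}$. We use the maximum norm on $\mathbb C^n$.

**Lemma 2.2.** *Consider a locally finite family of admissible hyperplanes. Let $C_R$ be the union of the sets $\operatorname{Crit}S$ over its flats meeting $\{|u|\le R\}$. On $\{|u|<R,\ W\notin C_R\}$ there is a smooth complex vector field $\xi$, tangent to all the hyperplanes, such that $dW(\xi)=1$ and*
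$$|\xi|\le 2/\operatorname{dist}(W,C_R),\qquad |\xi|\le C|\operatorname{Im}W|^{-1/2}\ \text{ where }\operatorname{Re}W=L .$$
*The constant $C$ depends only on $\min\ell_j$.*

*Proof.* Let $S$ be the smallest flat through $u$, and put $A=\sum c_B|\sinh v_B|$. There is a vector tangent to $S$ with $dW(\xi)=1$ and $|\xi|=1/A$. Since $|\cosh v-1||\cosh v+1|=|\sinh v|^2$, the smaller of these two factors is at most $|\sinh v|$ and at most $|\sinh v|^2$. The first inequality gives $A\ge\operatorname{dist}(W,\operatorname{Crit}S)$.

Suppose $\operatorname{Re}W=L$ and this distance is less than $d=\frac12\min\ell_j$. Then all $c_B\ge d$, and the second inequality gives $|\operatorname{Im}W|\le A^2/d$. If the distance is at least $d$, then $A^2\ge d|\operatorname{Im}W|$ holds as well.

Near $u$, take the constant field $\xi$ divided by $dW(\xi)$. A partition of unity completes the proof. ∎

Let $\mathcal A$ consist of the hyperplanes $u_i\pm u_j\in2\pi i\mathbb Z$ and $u_j\in\pi i\mathbb Z$, and let $U$ be their complement. Fix a finite set $\mathcal C\subset\mathbb R$ containing the numbers $\sum\pm\ell_j$ for all integrals under consideration. By Lemma 2.2, $W:U\to\mathbb C$ is locally trivial over $\mathbb C\setminus\mathcal C$. Thus
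$$\mathbb H=H_n\big(U,U\cap W^{-1}(t);\mathbb Q\big),\qquad\operatorname{Im}t>0,$$
is a module over $\mathcal R=\mathbb Q[\pi_1(\mathbb C\setminus\mathcal C)]$. Let $m_c$ be the counterclockwise loop from the upper half-plane around $c\in\mathcal C$. The translations $T_j:u_j\mapsto u_j+2\pi i$ commute with $\mathcal R$.

On any flat, the critical points of $W$ with value $L$ lie in $2\pi i\mathbb Z^n$. The usual localisation of Picard–Lefschetz theory therefore applies. For $t$ near $L$, the relative homology groups formed in small balls about these lattice points add up to a direct summand $M$ of $\mathbb H$, and $(m_L-1)\mathbb H\subset M$. For $\Gamma\in M$ and an integrand $f$ as above, the period
$$\langle f,\Gamma\rangle=\int_{\Gamma(t)}f\,du$$
is defined for $t$ near $L$.

We call the translates of the classes $\Gamma_\eta$ *chamber classes*. All of this applies equally to each flat of $\mathcal A$ through a lattice point, with the lengths $\ell_B$ and the translations $T_B$. Let $F_d\subset M$ be spanned by the iterated Leray tubes over chamber classes of flats of dimension at most $d$, and put $F_{-1}=0$.

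**Lemma 2.3.** *We have $M=F_n$, and $F_{n-1}$ is the kernel of $M\to H_n(\mathbb C^n,W^{-1}(t))$.*

*Proof.* In a ball about a lattice point, remove the hyperplanes one at a time. Before the first step, the homology is spanned by the thimble $\{W\le t\}$. At each step, Leray's exact sequence shows that the kernel of the map to the previous group consists of tubes over classes in the new hyperplane. By induction on the dimension, these classes are combinations of chamber classes. The tube over a chamber class is the difference of the two adjacent chamber classes. So chamber classes span $M$.

All chamber classes at one lattice point map to the same thimble, and thimbles at different points are independent. This gives the kernel. ∎

**Lemma 2.4.** *Let $p$ be a rational polynomial without constant term in symbols $p_{\ell,m}$, where $\ell>0$ and $m\ge1$. There is $\hat p\in(m_L-1)\mathcal R$, depending only on $p$, $L$ and $\mathcal C$, with the following property. If $\Gamma$ is an iterated tube over a chamber class of a flat of dimension $d$, then*
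$$\hat p\,\Gamma\equiv p\,\Gamma \pmod{F_{d-1}},\qquad\text{where}\quad p_{\ell,m}=\sum_{B:\ \ell_B=\ell}(2+T_B+T_B^{-1})^m .$$

*Proof.* Tubes commute with monodromy. By Lemma 2.3 it is enough to work in the flat with no hyperplanes removed. So consider $K=H_d(\mathbb C^d,W^{-1}(t))$. We have $K=\bigoplus_cK_c$, where $K_c$ is spanned by the thimbles over the upward ray from $c$.

Turn these rays to the right until they lie just above the real axis, and express their thimbles by those just below it. Pushing a ray across the critical values one at a time, starting from the right, shows that the transition matrix is
$$S^+|_{K_c}=1+\sum_{c'>c}(1-m_{c'}).$$
Turning to the left gives $S^-|_{K_c}=1+\sum_{c'<c}(1-m_{c'}^{-1})$. The term with index $c'$ takes values in $K_{c'}$. Hence each component $K_c\to K_{c'}$ of $\log S^\pm$ is given by an element of $(m_{c'}-1)\mathcal R$ that does not depend on the flat.

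For a single function $\ell\cosh u$, the thimbles $\delta_a$ sit at the points $\pi ia$. A real ray from one critical value through the other lifts to paths from $\pi ia$ to $\pi i(a\pm1)$. So $S^\pm=1+e^\pm$, where $e^+$ sends $\delta_a$ to $\pm(\delta_{a-1}+\delta_{a+1})$ for odd $a$ and to $0$ for even $a$. The map $e^-$ does the same with the parities exchanged. The two neighbours have equal coefficients by the symmetry $u\mapsto-u$. Thus
$$e^+e^-+e^-e^+=x:=\pm(2+T+T^{-1}),$$
with a universal sign.

Thimbles of a sum of functions of separate variables are products of thimbles. Therefore $S^\pm=\bigotimes_B(1+e_B^\pm)$ and $\log S^\pm=\sum_Be^\pm_B$. The components that change $c$ by $\pm2\ell$ are $E^\pm=\sum_{\ell_B=\ell}e_B^\pm$. With $h=[E^+,E^-]$ we obtain
$$(\tfrac12\operatorname{ad}h)^{m-1}E^+=\sum_{\ell_B=\ell}x_B^{m-1}e_B^+ .$$
Applied after $E^-$, this acts on $K_L$ as $\sum_{\ell_B=\ell}x_B^m$. Sums and products give all $p$. ∎

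The components of $\log S^\pm$ are Écalle's alien derivatives, and the product formula is the Thom–Sebastiani principle. For irrational angles the poles of $f$ create further critical values, which may be dense in an interval. The next lemma shows that they do no harm.

**Lemma 2.5.** *Let $f_a$ be finitely many integrands of length $L$, and let $\Gamma_a$ lie in the corresponding spaces $M$. If $\sum_aw_a\langle f_a,\Gamma_a\rangle=0$, then $\sum_aw_a\langle f_a,r\Gamma_a\rangle=0$ for every $r\in(m_L-1)\mathcal R$.*

*Proof.* Add the polar hyperplanes of $f_a$ to $\mathcal A$. Only $O(R)$ hyperplanes meet $\{|u|\le R\}$, so $\#C_R=O(R^n)$. By the Borel–Cantelli lemma, almost every real $t_0$ satisfies $\operatorname{dist}(t_0,C_R)\ge R^{-n-2}$ for all large integers $R$ and all $a$.

Represent a given element $b\in\pi_1(\mathbb C\setminus\mathcal C)$ by the following path. It rises vertically from a point just above $L$ to $L+i$. It then runs along the lines $\operatorname{Im}t=\pm1$, crossing the real axis vertically at finitely many such points $t_0$. Finally it descends from $L+i$ towards $L$.

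Transport $\partial\Gamma_a$ along this path by the field of Lemma 2.2, and add the swept chain to $\Gamma_a$. As long as the points stay in $\{|u|<R\}$, they move by $O(\log R)$ in total, however close to $L$ the path ends. So for large $R$ they never leave this ball. The chains avoid all the hyperplanes. Their periods therefore continue the given relation analytically, and their classes in $\mathbb H$ are $b\Gamma_a$.

Now $R$ is fixed and $C_R$ is finite. Continue once more around a circle about $L$ that encloses no other point of $C_R$, and subtract. The difference localises in small balls about lattice points, where the poles of $f_a$ lie in $\mathcal A$. Since $M$ embeds in $\mathbb H$, the resulting local class is $(m_L-1)b\Gamma_a$. ∎

### 2.4 Linear independence

**Proposition 2.6.** *Let $\sum_aw_aI_a=0$ be a relation among chain integrals of length $L$, in which every term that is not rational has level at most $n$, where $n\ge2$. Fix $W=\sum_{j=1}^n\ell_j\cosh u_j$ and put*
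$$f^{\rm sym}(u;s)=\sum_{a,\,\omega}w_af_a(\omega u;\omega s).$$
*Here $a$ runs over the terms of level $n$ that are not rational, and $\omega$ runs over the signed permutations with $W_a\circ\omega=W$.*

1. *If no term of level $n$ is mixed, then $f^{\rm sym}=0$.*
2. *If $n=2$, then the terms of $f^{\rm sym}$ that depend only on $u_2-u_1$ and $s_2-s_1$ add up to zero.*

*Proof.* We prove (1) in three steps and then describe the changes for (2).

*Step 1: shifting the variables.* Reorder the variables so that $W_a=W$ for the terms occurring in $f^{\rm sym}$. Choose an even $q$ with $q\nu\in\mathbb Z$ for all rational $\nu$. Then $Q_B=2-T_B^q-T_B^{-q}$ is a polynomial in $2+T_B+T_B^{-1}$ without constant term.

For each $\ell$ occurring $m(\ell)$ times among $\ell_1,\dots,\ell_n$, take the elementary symmetric polynomial of degree $m(\ell)$ in the $Q_B$ with $\ell_B=\ell$. Let $E$ be the product of these polynomials. By Newton's identities, Lemma 2.4 applies to $E$. On a flat of dimension at most $n$ we have $E=0$ unless its lengths are $\ell_1,\dots,\ell_n$. In that case $E=Q_1\cdots Q_n$.

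For large $N$, the operator $\hat E^N$ thus acts as follows.

- For a term occurring in $f^{\rm sym}$, it annihilates $F_{n-1}$ and equals $Q:=(Q_1\cdots Q_n)^N$ modulo $F_{n-1}$.
- For a rational term of any level, it maps $M$ into $\sum_j(T_j^q-1)M$, where all periods vanish by periodicity.
- For every other term, it annihilates $M$.

For $m\in\mathbb Z^n$ let $p=\sum_\omega T^{\omega m}$, summed over the signed permutations preserving $W$. This is a constant plus a polynomial as in Lemma 2.4. Applying Lemma 2.5 with $r=\hat E^N\hat p$ gives
$$\sum_{a,\omega}w_a\big\langle f_a(\,\cdot+2\pi i\,\omega m),\ \hat E^N\Gamma_a\big\rangle=0.$$
The classes $\hat E^N\Gamma_a$ do not depend on $m$, and they involve only finitely many lattice points.

Let $s\in i\mathbb R^n$. Since $\psi$ vanishes on $\mathbb Q$, Kronecker's theorem gives a sequence of $m\in q\mathbb Z^n$ with $e^{2\pi i\nu m_j}\to e^{\psi(\nu)s_j}$ for all $j$ and $\nu$. Along it, $f_a(u+2\pi i\omega m)\to f_a(u;\omega s)$. Hence
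$$\sum_{a,\omega}w_a\big\langle f_a(\,\cdot\,;\omega s),\hat E^N\Gamma_a\big\rangle=0\tag{2.3}$$
whenever no irrational factor has a pole at one of these lattice points.

In case (1) the integrands are then holomorphic at these points, so the classes in $F_{n-1}$ contribute nothing. With $g=Qf^{\rm sym}$ we obtain
$$\int_{\mathbb R^n}e^{-kW(u)}g(u;s)\,du=0\qquad(k>0).\tag{2.4}$$
By holomorphy, this holds for all $s\in\mathbb C^n$ with $\operatorname{Im}s$ outside a locally finite union of walls.

*Step 2: $g=0$.* Each term of $g$ has one factor for each edge of a cycle through the indices $1,\dots,n$. Start with $C=\{1\}$ and impose polar equations one after another, each joining a new index to $C$. This gives a subspace $S$ of the $(u,s)$-space of the form
$$u_j=\varepsilon_ju_1+b_j(s)\quad(j\in C),\qquad\varepsilon_j=\pm1 .$$
The affine functions $b_j$ are unchanged by the translation $s_i\mapsto s_i+\varepsilon_i\varsigma$ for $i\in C$. When $C$ contains all indices, we allow one last polar equation, which fixes $u_1$. We claim that
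$$\int_{\{u\in\mathbb R^n:\ (u,s)\in S\}}\operatorname{Res}_S\big(e^{-kW}g\big)=0\tag{2.5}$$
for generic $s$ among those for which the domain is non-empty.

For $C=\{1\}$ this is (2.4). Given (2.5), move $\operatorname{Im}\varsigma$ across a value at which poles meet the domain. By genericity, these poles all have the form $u_j=\varepsilon u_1+b(s)$ with the same $j\notin C$ and the same $\varepsilon$. At the last step they have the form $u_1=b(s)$. The jump of (2.5) vanishes. It is a sum, with coefficients $\pm2\pi i$, of the integrals (2.5) for the resulting subspaces $S'$. We separate these by their thresholds $\mu=\min_{S'}W$.

On the wall we have $b=-\kappa z+b^0$. Here $\kappa$ is the colour of the factor, and $z=\operatorname{Re}(s_j-\varepsilon s_1)$, or $z=\operatorname{Re}s_1$ at the last step. The function $b^0$ is linear in the numbers $\operatorname{Re}(s_i-\varepsilon_is_1)$ with $i\in C$. For fixed values of these numbers, $\mu$ is a proper strictly convex function of $b$, and this function is the same for all $S'$.

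When these numbers vanish, the function is even. Hence $\mu$, as a function of $s$, determines $|\kappa|$, and so it determines $\kappa$ by (2.1). The position of the minimum in $z$ then determines $b^0$. Thus different $S'$ have different thresholds for generic $s$. Their integrands are real analytic, and (S) proves the claim.

Next we show, by descending induction on $C$, that all the residues vanish. For the zero-dimensional integrals this is (2.5) itself.

Suppose that $C$ contains all indices and $u_1$ is free. The residue is $e^{-kW}(g_1-kg_2\,\partial_jW)$, where $g_2$ comes from a possible double pole when the last index $j$ was joined. We have just seen that $g_1$ has no poles in $\varsigma$. Since $\psi$ has rational values, $g_1$ is rational in $e^{\varsigma/N'}$ for some integer $N'$. Each of its terms either is independent of $\varsigma$ and $u_1$, or tends to $0$ as $\operatorname{Re}\varsigma\to\pm\infty$. So $g_1$, like $g_2$, is independent of $u_1$, and (2.5) becomes
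$$g_1K_0(k\mu)-k\,g_2\,\frac{\partial\mu}{\partial b}\,K_1(k\mu)=0 .$$
Hence $g_1=g_2=0$.

For smaller $C$, the function $\operatorname{Res}_Sg$ has no poles in $\varsigma$ by induction. All its terms tend to $0$ as $\operatorname{Re}\varsigma\to\pm\infty$, so it vanishes. For $C=\{1\}$ this says $g=0$.

*Step 3: removing $Q$.* Let $F$ be a finite combination of translates of $f^{\rm sym}$ with $(T_j^q-1)F=0$. The polar hyperplanes of $F$ that involve $s_j$ form a $T_j^q$-invariant set. This set lies in finitely many progressions whose differences are irrational multiples of $2\pi i$, so it is empty. As before, $F$ is constant in $s_j$ and tends to $0$, so $F=0$. Removing the factors of $Q$ one at a time proves (1).

*The case (2).* Step 1 remains valid up to (2.3), but a rational factor may have a pole on $u_1=\pm u_2$. So (2.4) holds with a contour $\mathbb R^2+i\eta$ and with additional merged terms. These are integrals of a single irrational factor over the lines $u_1=\pm u_2$.

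Take the jump across a wall $\operatorname{Im}(s_2-s_1)=\text{const}$ at a point with $z\neq0$. Merged terms on $u_1=u_2$ do not jump. Those on $u_1=-u_2$ jump by multiples of $e^{-k\mu}$, where $\mu$ is the minimum of $W$ on the polar line $u_2-u_1=-\kappa z$ if $\ell_1=\ell_2$, and is a larger value otherwise. Point masses away from the thresholds are the only singularities there, so they cancel among themselves. Separating thresholds as above gives, on each polar line,
$$\int_{\mathbb R+i\eta'}e^{-kW}(g_1-kg_2\,\partial_2W)\,du_1+\text{(point masses)}=0 .$$
Here $g_1$ is a constant plus terms that decay at both ends of the line. The constant and $g_2$ are the polar coefficients of the part of $g$ that depends only on differences.

As $k\to0$, only the constant contributes a term $\log k$. As $k\to\infty$, only $g_2$ contributes a term of size $k^{1/2}e^{-k\min W}$. So both vanish. This part of $g$ therefore has no poles in $s_2-s_1$, and it is zero. Step 3 applies as before. ∎

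We will use (2) only with $\ell_1=\ell_2$. In that case a rational pole on the polar line, like each point mass, sits exactly at the minimum of $W$.

**Corollary 2.7.** *If $n\ge3$ in case (1), then the sum of the irrational terms of level $n$ is a combination of terms merged from them. The same holds for any subfamily of these terms whose symmetrised integrands cancel.*

*Proof.* Average each integral over the signed permutations and move all contours to a common $\eta$. The integrands cancel, and only the residues remain. ∎

## 3 Spectral invariants for polygons

The Green's function of a cone goes back to Sommerfeld. Multiple diffraction series like the one below appear in [St] and [HT], and similar closed chain integrals occur in [CV]. Leading singularities of the wave trace at diffractive orbits were computed in [Hi] and [FHH]. We need the complete contribution of each length, so we derive it here.

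### 3.1 Green's function and its trace

Let $G(x,y)$ be the kernel of $(\Delta+k^2)^{-1}$ on $X$, where $\Delta\ge0$ is the Friedrichs extension. A *path* from $x$ to $y$ is a sequence of $m+1\ge1$ segments, of lengths $\ell_0,\dots,\ell_m$, joined at points of $\Sigma$. Its angles $\theta_j$ are defined as for chains. Its *term* is
$$\frac1{4\pi}\int_{\mathbb R^{m+1}}e^{-k\sum\ell_j\cosh u_j}\prod_{j=1}^mD_{\alpha_j}\big(\theta_j+i(u_j-u_{j-1})\big)\,du.\tag{3.1}$$
By convention, an angle $\theta_j\equiv\pm\pi$ is read as $\pm(\pi+0)$.

Let $\varphi,\varphi'$ be the directions of the first and last segment in charts at $x$ and $y$. Put $w=\varphi+iu_0$, $w'=\varphi'+iu_m$ and $e(w)=(\cos w,\sin w)$. With $w,w'$ as integration variables, the contours can be kept fixed locally. The integrand then depends on $x,y$ only through $\exp\big(k\langle e(w),x\rangle-k\langle e(w'),y\rangle\big)$.

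**Lemma 3.1.**

1. *Fix regular points $x_0,y_0$, a direction at each, and a generic $R$. Consider the paths of length less than $R$ whose first and last segments tend to these directions as $(x,y)\to(x_0,y_0)$. Insert into their terms a factor $h(w,w')$ that is holomorphic and of exponential growth near the contours. Then their sum is continuous at $(x_0,y_0)$.*
2. *For large $k$, the function $G(x,y)$ is the sum of all terms (3.1).*

*Proof.* (1) Fix $x$, and let $y$ approach a point from one side of an arriving line. Follow the line backwards on that side. It passes points $v_1,v_2,\dots$ of $\Sigma$.

Consider the terms whose last segment starts at $v_i$ and tends to the line. Their limit agrees with our convention, except for the paths that arrive at $v_i$ along the line. For these the angle tends to $\pm(\pi-0)$. By (2.2), the correction is minus the conventional value of these paths with $v_i$ erased. So the sum over $i$, together with any direct segments from $x$, telescopes to the conventional value at the limit point.

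Hence the sum is continuous in $y$. By reversing paths, it is continuous in $x$. It is piecewise smooth with locally bounded derivatives, so it is jointly continuous.

(2) Convolution with $D_\alpha(\theta+i\,\cdot)$ is bounded on $L^2(\mathbb R)$, uniformly in $\theta$. Hence, for $m\ge1$, the term (3.1) is at most
$$C^me^{-k(\ell_1+\dots+\ell_{m-1})}K_0(2k\ell_0)^{1/2}K_0(2k\ell_m)^{1/2}.$$
For large $k$ the series converges absolutely, and so do the series of one-sided derivatives. Each term solves $(\Delta_y+k^2)u=0$ off finitely many segments. By (1), the jumps of the values and of the normal derivatives cancel. So the sum solves the equation away from $x$ and the cone points, and it has the correct singularity at $x$.

At distance $r$ from a cone point the sum is $O(|\log r|^{1/2})$. Separation of variables then shows that it is bounded and of finite energy there. This characterises $G$. ∎

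For a closed chain $c$ with $n(c)$ segments, replace each $\theta_j\equiv\pm\pi$ by $\pm(\pi+\epsilon)$. Let $F_c(k)$ be the finite part of $\int_{\mathbb R^n}e^{-kW}f\,du$ as $\epsilon\searrow0$. Call $c$ *straight* if it is even and either all $\theta_j\equiv\pi$ or all $\theta_j\equiv-\pi$.

If $c$ is not straight, the displacements can be realised by a contour shift, so $F_c$ is a chain integral. If $c$ is straight, we move the contour across the poles one after another. This writes $F_c$ as a chain integral with integrand $f$, plus merged terms, plus an elementary term.

Put $\zeta_\tau(k)=\int_XG(x,\tau x)\,dx$, where for $\tau=\mathrm{id}$ the path of length zero is omitted.

**Proposition 3.2.** *There are constants $c_\tau,c_\tau'$ and a discrete set of lengths $L>0$ such that, for every $R$,*
$$2k\,\zeta_\tau(k)=c_\tau+\frac{c'_\tau}k-\frac{d}{dk}\sum_{L<R}T_{\tau,L}(k)+O(e^{-k(R-1)}).$$
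*Up to an elementary term of length $L$, the function $T_{\tau,L}$ is the sum of $F_c/n(c)$ over the closed chains of length $L$ belonging to $\tau$.*

*Proof.* We may take $R$ generic. Paths of length at least $R$ contribute to the error. For $\tau=\mathrm{id}$, the single segments that close up smoothly fill cylinders and contribute multiples of $K_0(kL)$, which are of the elementary kind. We set these aside.

Pull $w'$ back to $x$ by $\tau$. Let $V(x)$ be the sum of the remaining terms, each with the vector factor
$$h=\frac{e(w)-e(w')}{k\,\langle e(w)-e(w'),e(w)-e(w')\rangle}=\frac{e\big(\frac{w+w'+\pi}2\big)}{2k\sin\frac{w-w'}2}$$
inserted. Then $\operatorname{div}V$ is the sum of these terms. We apply the divergence theorem outside small discs about the cone points.

*Bounds.* If a factor, including $h$, is close to a pole on the contour, we shift the contours so as to increase its distance from the pole. The only obstruction occurs when $\tau=\mathrm{id}$ and all $m+1$ factors are close to poles. Then the signed distances add up to the rotation angle of the holonomy, which does not depend on $x$. If this angle is nonzero, we distribute it evenly among the factors. If it is zero, the distances have both signs as long as $x$ is off the polar line, and they can still be increased.

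So each term has bounded one-sided limits away from the cone points. At distance $r$ from a cone point, we use the exponential decay of $D_\alpha$ and the bound $|h|\le Ce^{(|u_0|+|u_m|)/2}$. They show that a term is $o(1/r)$ unless the whole path has length $O(r)$. The flux of these short paths is $k^{-2}$ times a function of $kr$. In the limit it gives $c'_\tau$. The jumps of $V$ along the curves where a path has length exactly $R$ belong to the error.

*Jumps.* By Lemma 3.1 (1), the only other jumps come from the pole of $h$. They occur where the first and last segment have the same direction at $x$. Let $x_0$ be a generic point of such a line, and take this direction as the positive horizontal axis. Then $\operatorname{Re}(w-w')<0$ above the line and $\operatorname{Re}(w-w')>0$ below it.

Replace $w-w'$ by $w-w'+\epsilon$ in the denominator of $h$, and restore the cylinder terms. The resulting sum $V^\epsilon$ is continuous at $x_0$ by Lemma 3.1 (1). The cylinder terms are multiples of $1/\sin(\epsilon/2)$ and have finite part zero. Hence the limits of $V$ from above and below are the finite parts of $V^\epsilon(x_0)$ as $\epsilon\nearrow0$ and $\epsilon\searrow0$, respectively.

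Near its pole, the vertical component of $h$ is $\cosh u_0/(k(w-w'))$. So the jump is obtained by replacing $h$ with $-\frac{2\pi}k\cosh u_0\,\delta(u_0\mp u_m)$, where the lower sign belongs to $\sigma$.

For $m=0$ and $\tau=\sigma$, this gives a multiple of $e^{-kL}/k$. The case $L=0$ yields $c_\tau$.

For $m\ge1$, the first and last segments join to form the first saddle connection of a closed chain $c$. Integrating along it, the contribution to $2k\zeta_\tau$ is
$$\int\ell_1\cosh u_1\;e^{-kW}f\,du .$$
If $c$ is straight, we first cross the poles as in the decomposition of $F_c$. The computation applies to every resulting term except the last, which has one vertex. The jump of that term is the residue at a double pole, and it is elementary.

Averaging over cyclic shifts of the chains replaces $\ell_1\cosh u_1$ by $W/n$. This gives $-F_c'/n$. ∎

### 3.2 Closed chains as spectral invariants

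From now on, $\Omega$ is totally irrational and $\Omega'$ is any polygon with the same Dirichlet spectrum or the same Neumann spectrum. Primes refer to $\Omega'$. Put $T_L=T_{\mathrm{id},L}\mp T_{\sigma,L}$, with the upper sign in the Dirichlet case.

**Lemma 3.3.** *For every $L$, the functions $T_L$ of $\Omega$ and $\Omega'$ agree.*

*Proof.* The resolvent kernel of $\Omega$ is $G(x,y)\mp G(x,\sigma y)$. With $\zeta=\zeta_{\rm id}\mp\zeta_\sigma$ we obtain
$$2\sum_j\Big(\frac1{\lambda_j+k^2}-\frac1{\lambda_j+k_0^2}\Big)=\zeta(k)-\zeta(k_0)-\frac{|\Omega|}\pi\log\frac k{k_0}.$$
The area is a spectral invariant and $\zeta(k)\to0$ as $k\to\infty$. So the spectrum determines $\zeta$. Now apply Proposition 3.2 and (S). ∎

**Lemma 3.4.** *The set $\Sigma'$ is non-empty and consists of irrational points.*

*Proof.* Suppose not. There are two cases.

(a) If $X'$ has no irrational point, let $\mathcal S$ be the set of shortest oriented saddle connections of $X$.

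(b) If $\Sigma'$ has points of both kinds, let $\mathcal S$ be the set of shortest saddle connections of $X'$ from an irrational to a rational point.

Let $\ell$ be their length, and consider the relation of Lemma 3.3 for $L=2\ell$. In case (a), all terms that are not rational have level at most $2$. In case (b), a mixed chain has at least two segments of length at least $\ell$, so it has level $2$. Using Corollary 2.7, we then lower the irrational terms to level at most $2$. In both cases, Proposition 2.6 (2) applies with the lengths $(\ell,\ell)$.

Identify an element of $\mathcal S$ with the pair $(a,J_\ell a)$ of its end directions. Put $y=u_2-u_1$ and $z=s_2-s_1$. Up to a common nonzero factor, the chains formed from $\mathcal S$ contribute
$$\sum D_\alpha\big(b-a+i(y+\kappa z)\big)\,D_{\bar\alpha}\big(\bar b-\bar a+i(y+\bar\kappa z)\big),\tag{3.2}$$
summed over all $(a,\bar a),(b,\bar b)\in\mathcal S$ with the same endpoints.

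Let $\chi$ be the indicator function of $\mathcal S$, in the $\ell^2$-space over all pairs of directions. Let $A$ and $B$ be the rotations by $2\pi$ of the first and the second direction. At $z=0$, the coefficient of the double pole of (3.2) at $iy=-(2m+1)\pi$ is a fixed multiple of the integer
$$n_m=\big\langle(AB)^m(A-1)(B-1)\chi,\chi\big\rangle .$$

In case (a), the sum (3.2) vanishes, so all $n_m=0$. On the other hand, $\sum_mn_m=\|(B-1)\bar\chi\|^2$, where $\bar\chi$ is the push-forward of $\chi$ to the set of $AB$-orbits. On this set $B$ has only infinite orbits, and $\bar\chi\ne0$ has finite support. This is a contradiction.

In case (b) we have $\bar\kappa=0$, and (3.2) equals a sum of irrational terms. These have no pole along the line $iy=-(2m+1)\pi$. Take the residue along this line, and then the residue at $z=0$. We obtain $\sum_\kappa n_{m,\kappa}/\kappa=0$, where the integer $n_{m,\kappa}$ is the part of $n_m$ of colour $\kappa$. Since $\psi(1/\kappa)=1$, applying $\psi$ gives $n_m=0$ again.

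Now $B$ has finite order on the directions at rational points. Decompose $\chi=\sum\chi_\beta$ into eigenvectors of $B$ with eigenvalues $\beta$. The orbits of $AB$ are infinite. Hence
$$p_\beta(\delta)=\sum_m\langle(AB)^m\chi_\beta,\chi_\beta\rangle e^{-im\delta}$$
is a non-negative trigonometric polynomial, which is nonzero if $\chi_\beta\ne0$. We have
$$0=\sum_mn_me^{-im\delta}=\sum_{\beta\ne1}p_\beta(\delta)\,(e^{i\delta}\beta^{-1}-1)(\beta-1).$$
For small $\delta$, all the coefficients of the $p_\beta$ have positive real part. So $\chi_\beta=0$ for $\beta\ne1$, that is, $B\chi=\chi$. This is impossible, because $a$ determines $J_\ell a$, while $B$ moves every direction at $\Sigma'$. ∎

A *word* $w=(\theta_0;\ell_1,\kappa_1,\theta_1;\dots;\ell_n,\kappa_n,\theta_n)$, with real $\theta_j$, acts on $\Theta\sqcup\Theta'$ as a partial injection. First rotate by $\theta_0$. Then, for each $j$, apply $J_{\ell_j}$, require that the point reached has colour $\kappa_j$, and rotate by $\theta_j$. Put
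$$N_\tau(w)=\#\{a\in\Theta: wa=\tau a\}.$$
For $\theta_0=0$ this counts closed chains with prescribed lengths, colours and angles. A nonzero $\theta_0$ can be absorbed into $\theta_n$.

**Proposition 3.5.** *If $n\ge3$ and the colours of $w$ are not all equal, then $N_\tau(w)=N'_\tau(w)$ for $\tau\in\{\mathrm{id},\sigma\}$.*

*Proof.* Fix $L$. We use descending induction on $n$. The hypothesis is that the relation of Lemma 3.3 has been reduced to the terms $\pm F_c/n(c)$ with $n(c)\le n$, together with monochromatic terms of level at most $n$ and elementary terms. By Lemma 3.4 and Proposition 2.6 (1), we have $f^{\rm sym}=0$.

After a cyclic shift we may assume $\kappa_1\ne\kappa_2$. The forms $z_j=i\rho_j(u+\kappa_js)$ are then linearly independent. Take the iterated residue of $f^{\rm sym}$ along $z_1=b_1,\dots,z_n=b_n$, in this order, with real $b_j$.

We determine the terms that contribute. At step $j<n$, a term needs a factor with form $\rho(u+\kappa s)$, where $\rho=u_{j+1}-u_i$ and $\kappa=\kappa_i=\dots=\kappa_j$. The index $i$ must be an end of the path $1,\dots,j$ already used. For $j\ge2$ the choice $i=1$ is excluded by $\kappa_1\ne\kappa_2$, so $i=j$.

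The last factor joins $n$ to $1$. As $n\ge3$ and $\kappa_1\neq\kappa_2$, its form lies in the span of $z_1,\dots,z_n$ only if it is a multiple of $z_n$. So exactly the terms whose factors have the forms $z_1,\dots,z_n$ contribute.

The signed permutations preserving this pattern are generated by the cyclic shift, the reversal and $u\mapsto-u$. They correspond to shifting, reversing and reflecting chains, so they only produce a constant factor. Writing $d(\theta)=N_\tau(w)-N_\tau'(w)$ as a function of $\theta=(\theta_1,\dots,\theta_n)$, we obtain
$$\sum_{\varepsilon\in\{\pm1\}^n}\varepsilon_1\cdots\varepsilon_n\;d(\pi\varepsilon-b)=0\qquad\text{for all }b\in\mathbb R^n.$$
Because the angles are irrational, $d$ has finite support on every coset of $2\pi\mathbb Z^n$. Difference operators are injective on such functions, so $d=0$.

It remains to restore the hypothesis. The identity $D_\alpha(z)=\sum_{r=0}^{e-1}D_{e\alpha}(z+r\alpha)$ lets us pass to one common period for each colour. Thus the sum of the $F_c$ with given $\tau$, lengths and colours depends only on $N_\tau$. So the chains of level $n$ that are not monochromatic cancel exactly. By Corollary 2.7, the monochromatic terms of level $n$ can be replaced by monochromatic terms of lower level. ∎

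### 3.3 Consequences for polygons

The *type* of $a\in\Theta\sqcup\Theta'$ is the set of words defined at $a$. Let $\mathsf t$ be the type of the initial direction of a saddle connection. We claim that for every word $w$ and $\tau\in\{\mathrm{id},\sigma\}$,
$$\#\{a\in\Theta\text{ of type }\mathsf t: wa=\tau a\}=\#\{a\in\Theta'\text{ of type }\mathsf t: wa=\tau a\}.\tag{3.3}$$

Some word in $\mathsf t$ has finite domain. So we can choose $w_1,\dots,w_r\in\mathsf t$ whose common domain is the finite set of directions whose type contains $\mathsf t$. Let $e$ be the word that runs forth and back along each $w_i$ in turn. It is the identity on this set and is undefined elsewhere.

Both surfaces have at least two colours, so we can arrange that $e$ satisfies the assumptions of Proposition 3.5. Applying that proposition to $we$ gives (3.3) with "of type containing $\mathsf t$" in place of "of type $\mathsf t$". Descending induction over the finitely many types containing $\mathsf t$ gives (3.3).

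**Corollary 3.6.** *If a polygon is isospectral to a totally irrational polygon, then both have the same number of vertices, the same multiset of angles and the same Euler characteristic.*

*Proof.* Call two points of $\Sigma\sqcup\Sigma'$ equivalent if they carry directions of the same type. For each equivalence class, choose such a type $\mathsf t$ belonging to a saddle connection. The rotations preserving $\mathsf t$ form a group $\alpha_{\mathsf t}\mathbb Z$. A point of the class with angle $\alpha$ carries $\alpha/\alpha_{\mathsf t}$ directions of type $\mathsf t$.

Apply (3.3) to the rotation by $\theta$. It shows that the sum of $\alpha/\alpha_{\mathsf t}$, over the points of the class with $\theta\in\alpha\mathbb Z$, is the same for both surfaces. By induction on $\theta\in\alpha_{\mathsf t}\mathbb N$, each angle occurs equally often.

So the irrational angles of the two polygons agree. By Lemma 3.4, any further angle of $\Omega'$ has the form $\pi/m$ with $m\ge2$. It would increase the constant term in (1.1), so there is none. The Gauß–Bonnet theorem gives the Euler characteristic. ∎

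**Theorem 3.7.** *Let $\Omega$ be a totally irrational polygon and $\Omega'$ any polygon. The following are equivalent:*

1. *$\Omega$ and $\Omega'$ have the same Dirichlet spectrum.*
2. *$\Omega$ and $\Omega'$ have the same Neumann spectrum.*
3. *$\Omega$ and $\Omega'$ form a Sunada pair.*

*Proof.* That (3) implies (1) and (2) is Sunada's theorem in the form of [Be]. Indeed, a multiplicity of $Y/H$ is the average over $H$ of the character of an eigenspace of $Y$. In the Dirichlet case this character is multiplied by the orientation character.

Assume (1) or (2). By Corollary 3.6, there are no orbifold points. Let $\widetilde X$ and $\widetilde X'$ be the metric completions of the universal covers of $X\setminus\Sigma$ and $X'\setminus\Sigma'$. Words act on their directions too, and a direction has the same type as its projection. Fix $\mathsf t$ as above. By (3.3), both covers have directions $\tilde a$ and $\tilde a'$ of type $\mathsf t$.

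Lift a triangulation of $X$ to $\widetilde X$. Its dual graph is a tree. The type of a direction records, for every ray from its base point, the distance to the first cone point. So a triangle at $\tilde a$ maps locally isometrically to a triangle at $\tilde a'$ whose sides are saddle connections. Directions at corresponding corners are reached by the same words, so they again have equal types.

Continuing along the tree gives a local isometry $\widetilde X\to\widetilde X'$ that takes $\tilde a$ to $\tilde a'$. The same construction in the other direction gives its inverse. We identify the two covers.

Let $\mathcal G$ be the isometry group of $\widetilde X$. Let $H$ and $H'$ be the groups of lifts of $\{\mathrm{id},\sigma\}$ for the two surfaces, so that $\Omega=\widetilde X/H$ and $\Omega'=\widetilde X/H'$. By the construction above, the orientation-preserving elements of $\mathcal G$ act simply transitively on the directions of type $\mathsf t$. Each coset $Hg$ has an orientation-preserving representative $g$. Sending the coset to the projection $a$ of $g\tilde a$ identifies $H\backslash\mathcal G$ with the finite set of directions of type $\mathsf t$ in $\Theta$.

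Given $g_0\in\mathcal G$, choose a word $w$ with $w\tilde a=g_0\tilde a$. Then $gg_0g^{-1}$ maps $g\tilde a$ to $w(g\tilde a)$. So $g_0$ fixes the coset $Hg$ if and only if $wa=\tau a$, where $\tau=\mathrm{id}$ if $g_0$ preserves orientation and $\tau=\sigma$ otherwise. By (3.3), the actions of $\mathcal G$ on $H\backslash\mathcal G$ and $H'\backslash\mathcal G$ have the same character.

Let $\mathcal N$ be the normal core of the orientation-preserving part of $H\cap H'$. It has finite index in $\mathcal G$. Then $Y=\widetilde X/\mathcal N$ and the subgroups $H/\mathcal N$ and $H'/\mathcal N$ of $\mathcal G/\mathcal N$ satisfy Definition 1.1. ∎

**Corollary 3.8.** *Let $\Omega$ be simply connected and totally irrational. Suppose that it has three angles each of which is incommensurable with all its other angles. Then either spectrum determines $\Omega$ among all polygons.*

*Proof.* Let $\mathcal G^+$ be the orientation-preserving subgroup of $\mathcal G$. The sphere $X$ covers $\widetilde X/\mathcal G^+$ with degree $d=[\mathcal G:H]$. Points in one fibre have commensurable angles, so three points are totally ramified. The Riemann–Hurwitz formula gives $2\le2d-3(d-1)$. Hence $d=1$ and $H=\mathcal G=H'$. ∎

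For convex polygons no such assumption is needed.

**Corollary 3.9.** *A convex plane polygon whose angles are irrational multiples of $\pi$ is determined up to isometry, among all polygons, by its Dirichlet spectrum. The same holds for its Neumann spectrum.*

*Proof.* By Corollary 3.6, $\Omega'$ is a disc with all angles less than $\pi$, so it is a convex plane polygon. The mirrors of the reflections in $\mathcal G$ cut $\Omega$ and $\Omega'$ into equally many copies of a convex tile $C$, and adjacent tiles are mirror images. We may assume that there is more than one tile.

The *degree* of a vertex of the tiling is the number of tiles at it. A vertex of $C$ is of one of two kinds.

- It is a cone point of $\widetilde X$. Then its angle is irrational, and degree times angle is always less than $\pi$. The tile has at least one such vertex.
- It has an angle $\pi/m$, and the degree is $m$ or $2m$.

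In particular, a side of $C$ along which two tiles are glued has two non-obtuse ends. Since $C$ is not a rectangle, it has at most three non-obtuse vertices. A nontrivial rotation of $C$ would permute these freely. As two of them are adjacent, $C$ would be an equilateral triangle, which it is not. No mirror cuts $C$. So the stabiliser of $C$ in $\mathcal G$ is trivial, and the tiles of $\Omega$ correspond to $H\backslash\mathcal G$.

The common character therefore gives, for each side of $C$, the number of gluings along it. It also gives the cycle type of the product of the reflections in two adjacent sides. This is the multiset of degrees over a vertex of the first kind. We show that these data determine the tiling.

Unless $C$ is a non-obtuse triangle, gluings occur along at most two sides of $C$, and these are adjacent. Then the tiling is a fan, which is determined by the numbers of gluings. So let $C$ be a triangle with angles $\pi/2\ge x\ge y\ge z$ and sides $\mathsf a=xy$, $\mathsf b=xz$, $\mathsf c=yz$. Note that $x>\pi/3$ and $y>\pi/4$.

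*Case $x<\pi/2$.* The $x$-vertices have degree at most $2$. So the dual graph is a path or a cycle, in which $\mathsf c$ alternates with letters from $\{\mathsf a,\mathsf b\}$. If some $y$-vertex has degree at least $4$, then $y=\pi/3$ and the graph is the cycle $(\mathsf{ac})^3$.

Otherwise $\mathsf{cac}$ does not occur, so $\mathsf a$ occurs only at the ends of a path. In every case, the number of tiles and the numbers of the three letters determine the graph up to reversal.

*Case $x=\pi/2$.* Now $y$ and $z$ are irrational, and the $y$-vertices have degree at most $3$. Grouping the tiles about the right angles gives pieces of three kinds: isosceles triangles $P_y$ and $P_z$, with apex angles $2y$ and $2z$, and rhombi. The pieces are glued along hypotenuses. By the degree bound, each gluing involves a $P_z$. Moreover, at each $y$-vertex of a $P_y$ or of a rhombus at most one side is glued.

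If there is no rhombus, the tiling is a single $P_y$ or a fan of pieces $P_z$ with at most one $P_y$ at each end. At most one $z$-vertex has degree greater than $1$, and the $z$-degrees determine the tiling.

If a rhombus is glued to another piece, then $3y<\pi$. Hence $z>\pi/6$, and the $z$-degrees are at most $5$. So at each $z$-vertex of the rhombus there is attached nothing, or one $P_z$, or one $P_z$ followed by one $P_y$. These give the $z$-degrees $\{2\}$, $\{4\}$ and $\{5,1\}$. Two attachments must lie on opposite sides of the rhombus.

Thus a tiling with a rhombus has exactly two $z$-degrees greater than $1$, and the $z$-degrees again determine it. ∎

*Remark.* Irrationality is essential in Step 1 of Proposition 2.6. For rational angles, the shifts by $2\pi i$ produce only finitely many translates of an integrand. Uçar's conjecture for polygons with a rational angle will therefore need a further idea.
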